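\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}\newcommand{\A}{\mathsf A}\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cS}{\mathcal S}\newcommand{\cP}{\mathcal P}\newcommand{\cD}{\mathcal D}
\newcommand{\fq}{\mathfrak q}
\begin{document}
\title[Homogeneous linear forms in logarithms]{Homogeneous linear forms in logarithms:\\
the optimal exponent for sums of $S$-units}
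\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J86; Secondary 11J87, 11A63, 37P05}
\keywords{Linear forms in logarithms, Ridout's theorem, interpolation determinants, block complexity}

\begin{abstract}
Let $\alpha_1,\dots,\alpha_n$ be nonzero algebraic numbers of any degree, $S$ a finite set of primes
and $\eps>0$. We prove that
\[
|\alpha_1^{b_1}\cdots\alpha_n^{b_n}-1|\ \ge\ C\,\max_j|b_j|^{-\eps}
\]
whenever the left side is not zero and the integers $b_j$ have all their prime factors in $S$. The
constant $C>0$ is ineffective. For numbers of modulus one the exponent is optimal. A similar bound
holds when the $b_j$ are sums of boundedly many integral $S$-units of a number field, and when they run
through linear recurrence sequences. It follows that the digits of $\arccos(1/3)/\pi$ and of
$(\log2)/\pi$ have superlinear complexity in every base, and that under the map $4x(1-x)$ every
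algebraic orbit in $(0,1)$ has Lyapunov exponent $\log 2$. The proof uses an interpolation determinant
with separated weights, which is shown to be small at finite places as well as at infinite ones. The
Lang--Waldschmidt exponent for unrestricted $b_j$ is not reached.
\end{abstract}
\maketitle

\noindent\textit{Contribution and source attribution.}
Determinants with separated weights, the truncation of the logarithm and the use of a curve inequality
are due to OpenAI \cite{OAI}. They were applied to logarithms by Liu, Jiang and Zhang \cite{LJZ} and by
G.~V.~Chudnovsky \cite{L,C}. The paper \cite{C} is our starting point. The use of slopes is modelled on
Faltings and W\"ustholz \cite{FW}. Section~\ref{sec:new} describes the new steps and
Section~\ref{sec:rem} the borrowed ones. No theorem of \cite{OAI,LJZ,L,C} is assumed. The proofs have
not been formalized.

\section{Results}

\subsection{The theorem}
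Fix a number field $E\subset\C$ and a finite set $S$ of primes. For a nonzero integer $\beta$ of $E$,
let $\|\beta\|$ be the largest modulus of a conjugate of $\beta$. Let $[\beta]^{[E:\Q]}$ be the largest
divisor of $|N_{E/\Q}\beta|$ that is prime to $S$. Neither number changes when $E$ is enlarged, and
$[\beta]=1$ exactly when $\beta$ is an $S$-unit. For an algebraic $\alpha\ne0$, let $\rho(\alpha)$ be
the rank of the group generated by its conjugates.

\begin{theorem}\label{main}
Let $\lambda_1,\dots,\lambda_n$ be complex numbers such that the $\alpha_j=e^{\lambda_j}$ are
algebraic. For every $s\ge1$ and $\eps>0$ there is $C>0$ with the following property. Let
$b_0,\dots,b_n\in\Z[\ii]$ and $B\ge2$. For $1\le j\le n$, suppose that $b_j=\sum_l\beta_{jl}$ is a sum of
at most $s$ nonzero integers of $E$ with $\|\beta_{jl}\|\le B$. Then
\[
\Lambda=2\pi\ii\,b_0+b_1\lambda_1+\dots+b_n\lambda_n
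\]
either vanishes or satisfies
\begin{equation}\label{eq:main}
|\Lambda|\ \ge\ C\,B^{-\eps}\prod_{j,l}[\beta_{jl}]^{-1-\rho(\alpha_j)} .
\end{equation}
\end{theorem}

No independence of the $\lambda_j$ is required, and there is no condition on $b_0$.

\begin{corollary}\label{cor:pow}
Let $\alpha_1,\dots,\alpha_n$ be nonzero algebraic numbers and $\eps>0$. With constants $C>0$
independent of the $b_j$ and of $k$, the following hold whenever the left side is not zero.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item If $b_1,\dots,b_n$ are nonzero integers with all prime factors in $S$, then
\[
|\alpha_1^{b_1}\cdots\alpha_n^{b_n}-1|\ge C\max_j|b_j|^{-\eps}.
\]
\item If $u_1,\dots,u_n$ are integer sequences satisfying monic linear recurrences over $\Z$, then
\[
|\alpha_1^{u_1(k)}\cdots\alpha_n^{u_n(k)}-1|\ge Ce^{-\eps k}\qquad(k\ge0).
\]
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:dig}
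Let $\xi$ be an irrational real number such that $e^{2\pi\ii\xi}$ or $e^{2\pi\xi}$ is algebraic. Let
$p(k)$ be the number of distinct blocks of $k$ digits in the expansion of $\xi$ in an integer base
$b\ge2$. Then $p(k)/k\to\infty$.
\end{corollary}

\begin{corollary}\label{cor:dyn}
\textup{(a)} Let $f(x)=4x(1-x)$, and let $x\in(0,1)$ be an algebraic number whose orbit does not
contain $0$. Then $\frac1k\log|(f^{\circ k})'(x)|\to\log2$.

\textup{(b)} Let $F\in\Z[t]$ be nonzero, with Mahler measure $M(F)$. Let $q\to\infty$ through integers
with all prime factors in $S$ and with $\operatorname{Res}(F,t^q-1)\ne0$. Then
\[
\log|\operatorname{Res}(F,t^q-1)|=q\log M(F)+o(\log q).
\]
\end{corollary}

\subsection{Context}
If all $|\alpha_j|=1$, the left side in Corollary~\ref{cor:pow}(a) is at most $2$, so the exponent
cannot be positive. Nor can $\eps$ be $0$: by Furstenberg's theorem \cite{Fu}, the numbers
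$\alpha^{2^k3^l}$ are dense in the unit circle when $|\alpha|=1$ and $\alpha$ is not a root of unity.
For $n=1$ the corollary is the analogue for $(\arg\alpha)/\pi$ of Ridout's theorem \cite{R}.

Baker's method \cite{BW} gives an effective bound $\max|b_j|^{-\kappa}$, with $\kappa$ growing with the
degrees and heights of the $\alpha_j$. This yields $O(\log q)$ in Corollary~\ref{cor:dyn}(b), and it is
too weak to give the limit in (a). Lang and Waldschmidt \cite{La} conjectured that the true exponents
are those of the box principle. For logarithms of rational numbers and forms \emph{with a constant
term} this is the theorem of \cite{C}. For $n$ such logarithms without a constant term, \cite{C} gives
the exponent $n$, where $n-1$ is expected. For positive real algebraic numbers, \cite{CC} gives $n-1$
plus the rank of the conjugate tuples. Yu \cite{Y} has proved Ridout's theorem for $\pi$. In the optimal
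statements among these, the freely chosen integer multiplies $1$. In Theorem~\ref{main} it multiplies a
logarithm, namely $2\pi\ii$. We know of no earlier homogeneous estimate with an optimal exponent for
arbitrary algebraic numbers.

In December 2026 OpenAI announced a proof of Schanuel's conjecture. It has also announced estimates for
polynomial values that contain the irrationality exponent of $\pi$. We know these preprints only at
second hand, mainly from the account \cite{Fe}. We do not use them and have not been able to compare
our results with theirs.

\subsection{Structure of the proof}
Theorem~\ref{main} is deduced from a subspace theorem whose exceptional subspaces have a prescribed
shape. From now on $E$ is totally complex. We normalize $|\cdot|_v$ to extend the usual absolute value
of $\Q_v$, put $d_v=[E_v:\Q_v]/[E:\Q]$, and fix an identification $E_v=\C$ for each $v\mid\infty$.

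A \emph{pairing} is a bilinear map $\phi:\A\times\Gamma\to E^\times$, where $\A$ and $\Gamma$ are
lattices of ranks $g,r\ge0$, with $N=g+r\ge1$. This is a $1$-motive $[\Gamma\to\mathbb G_m^g]$ in the
sense of Deligne, but no theory of motives is needed. Put
\[
V=\A_\Q\oplus\Gamma^*_\Q,\qquad \Gamma^*=\operatorname{Hom}(\Gamma,\Z).
\]
Elements $a\oplus\ell$ of $V$, or of an extension of scalars of $V$, are called \emph{forms}.

\begin{definition}\label{def:special}
A subspace $W=W^{\A}\oplus W^\Gamma$ of $V$ is \emph{algebraic} if $\phi(\chi,\gamma)$ is a root of unity
whenever $\chi\in\A\cap W^\A$ and $\gamma\in\Gamma$ is annihilated by $W^\Gamma$. For $v\mid\infty$, a form
$\chi\oplus\ell\in\A_\Q\oplus\Gamma_\C^*$ is \emph{logarithmic at $v$} if there is an integer $e\ge1$ with
$e\chi\in\A$ and
\[
\exp(e\ell(\gamma))=\phi(e\chi,\gamma)\quad\text{in }E_v\qquad(\gamma\in\Gamma).
\]
For $v\mid\infty$, a subspace of $V\otimes E_v$ is \emph{special} if it is spanned by logarithmic forms.
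For finite $v$, it is \emph{special} if it equals $W\otimes E_v$ with $W$ algebraic.
\end{definition}

Let $\cS$ be a finite set of places containing the infinite ones. A \emph{weight system} assigns to each
$v\in\cS$ a basis $e_{v,1},\dots,e_{v,N}$ of $V\otimes E_v$ and real numbers $c_{v,1}\ge\dots\ge c_{v,N}$,
subject to one condition: if $c_{v,f}>c_{v,f+1}$, then $e_{v,1},\dots,e_{v,f}$ span a special subspace.
Such an index $f$ is a \emph{jump}. Put
\[
\deg V=\sum_{v\in\cS}d_v\sum_{l=1}^Nc_{v,l}.
\]
Let $\Pi(Q)$ be the set of $\cS$-integral forms $L\in V_E$ such that, for every $v\in\cS$,
\[
L=\sum_l\xi_{v,l}\,e_{v,l}\quad\text{with}\quad|\xi_{v,l}|_v\le Q^{c_{v,l}} .
\]

\begin{theorem}[Subspaces]\label{thm:sub}
If $\deg V<0$, there are finitely many proper algebraic subspaces $W$ of $V$ such that, for all large
$Q$, the set $\Pi(Q)$ lies in the union of the $W_E$.
\end{theorem}

Section~\ref{sec:red} derives Theorem~\ref{main} and its corollaries from Theorem~\ref{thm:sub}.
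Sections~\ref{sec:int}--\ref{sec:inj} prove a zero estimate, which supplies a nonzero determinant.
Sections~\ref{sec:ar} and~\ref{sec:an} bound this determinant from below and from above.
Section~\ref{sec:par} compares the two bounds.

\subsection{What is new relative to \texorpdfstring{\cite{C}}{[C]}}\label{sec:new}
\begin{enumerate}[leftmargin=2em]
\item \emph{Finite places.} In \cite{C} the matrix is close to one of small rank at the infinite place.
Here every special subspace, at any place, causes such a loss of rank (Lemma~\ref{lem:rank}). The
period $2\pi\ii$ pairs trivially with all characters, so the forms that do not involve it make up an
algebraic subspace. The gain from this subspace and its summands pays for the absence of a constant term.
\item \emph{Conjugates.} In \cite{CC} all embeddings are made useful by adding conjugate centers, at a
cost in the exponent. We make the conjugates into torus coordinates. For $S$-units this costs nothing.
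\item \emph{The zero estimate} allows centers with the same torus part. It needs no induction on the
torus and no mutual general position of the forms (Definition~\ref{def:gen}).
\item \emph{No exceptional subspace survives} in Theorem~\ref{main}, because of a degree computation
(Lemma~\ref{lem:deg}).
\end{enumerate}

\subsection{Conventions}
We write $\N=\{0,1,\dots\}$. The imaginary unit is $\ii$, and $i$ is an index. In
Sections~\ref{sec:ar}--\ref{sec:par} the letter $C$ denotes constants that depend only on the pairing and
the weight system. They may change from line to line.

\section{Reduction to Theorem \ref{thm:sub}}\label{sec:red}

\subsection{Algebraic subspaces and their degrees}
Intersections of algebraic subspaces are algebraic. At $v\mid\infty$ the logarithmic forms are a
$\Q$-structure on $V_\C$. Indeed, a $\Q$-basis of them consists of one logarithmic form above each
element of a basis of $\A$, together with $2\pi\ii$ times a basis of $\Gamma^*$, and this is a $\C$-basis
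of $V_\C$. Hence intersections of special subspaces are special at every place.

Let $W\ne0$ be algebraic. Let $\Gamma_0\subset\Gamma$ be the annihilator of $W^\Gamma$, and let $e$ be
the number of roots of unity in $E$. Then $\phi$ induces a pairing
\[
e(\A\cap W^\A)\times\Gamma/\Gamma_0\to E^\times,
\]
whose space of forms is $W$. Its algebraic subspaces and logarithmic forms are those of $V$ that lie in
$W$, respectively in $W_\C$. In particular $W\otimes E_v$ is special at every $v$.

A weight system restricts to $W$. Choose a basis of $W\otimes E_v$ whose vectors have their last nonzero
coordinates at distinct indices $l$, and give these vectors the weights $c_{v,l}$. The subspaces at the
jumps are intersections of $W\otimes E_v$ with special subspaces, so this is a weight system. It defines
$\deg W$, which takes only finitely many values as $W$ varies. The conditions defining
$\Pi(Q)\cap W_E$ agree with those of the restricted system up to factors independent of $Q$.

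For each $v\in\cS$, let $I_v$ be any set of $\dim W$ indices whose coordinates are independent on
$W\otimes E_v$. Then $W\otimes E_v$ meets the span of $e_{v,1},\dots,e_{v,f}$ in dimension at most
$\#(I_v\cap[1,f])$, for every $f$. Therefore
\begin{equation}\label{degI}
\deg W\le\sum_{v\in\cS}d_v\sum_{l\in I_v}c_{v,l}.
\end{equation}

Let $\Pi(Q,y)$ be the set $\Pi(Q)$ formed after subtracting $y$ from all weights at the infinite places.
This operation lowers $\deg W$ by $y\dim W$.

\begin{lemma}\label{lem:slope}
Let $W$ maximize $\sigma=\deg W/\dim W$ among the nonzero algebraic subspaces, and suppose $\sigma>0$.
Then, for all large $Q$, the space $W_E$ is spanned by elements of $\Pi(Q,\sigma/2)$.
\end{lemma}
\begin{proof}
Put $\eta=\sigma/(4N)$. After the shift by $\sigma+\eta$, every nonzero algebraic subspace has negative
degree. Apply Theorem~\ref{thm:sub} to $V$, then to each subspace it produces, and so on. Bounded factors
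and fixed denominators are absorbed by a slight increase of the weights. By induction on the dimension,
$\Pi(Q,\sigma+\eta)=\{0\}$ for large $Q$.

Consider the successive minima of the adelic box that defines $\Pi(Q)\cap W_E$, with respect to dilation
at the infinite places. The first minimum is at least $Q^{-\sigma-\eta}$. The box has volume
$\gg Q^{[E:\Q]\deg W}$. By Minkowski's second theorem over $E$ \cite[Theorem~3]{BV}, the product of the
minima is $\ll Q^{-\deg W}$. So the last minimum is $\ll Q^{-\sigma+N\eta}=Q^{-3\sigma/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Enlarge $E$ so that it is Galois and contains $\ii$ and the $\alpha_j$. Suppose the theorem is false.
Then there is a sequence of data with $\Lambda\ne0$ and
\[
|\Lambda|\,B^\eps\prod[\beta_{jl}]^{1+\rho(\alpha_j)}\to0 .
\]
Along it $B\to\infty$, because bounded $B$ and $|\Lambda|\le1$ leave only finitely many values of
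$\Lambda$. We may assume that the number of summands of each $b_j$ is fixed. Renumber all the summands as
$\beta_1,\dots,\beta_n$, repeating the $\lambda_j$ accordingly and changing $n$.

Each infinite place is given by a unique automorphism $\sigma_v$ of $E$ that fixes $\ii$. We identify
$E_v$ with $\C$ by $\sigma_v$. Since the original $b_j$ lie in $\Z[\ii]$,
\begin{equation}\label{conj}
2\pi\ii\,\sigma_v(b_0)+\sum_j\sigma_v(\beta_j)\lambda_j=\Lambda\qquad(v\mid\infty).
\end{equation}
Let $\cS$ consist of the infinite places and the places above $S$. We have
$B^{-[E:\Q]}\le|\beta_j|_v\le B$. After passing to a subsequence, the limits
\[
y_{v,j}=-\lim\frac{\log|\beta_j|_v}{\log B}\qquad(v\in\cS)
\]
therefore exist. Because the $\beta_j$ are algebraic integers,
\begin{equation}\label{signs}
n_j:=-\sum_{v\in\cS}d_vy_{v,j}=\lim\frac{\log[\beta_j]}{\log B}\ge0,
\qquad\sum_{v\mid\infty}d_vy_{v,j}\le0 .
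\end{equation}
With $y_0=\eps+\sum_j(1+\rho(\alpha_j))n_j$ we have $|\Lambda|\le B^{-y_0+o(1)}$.

\emph{The pairing.} Let $\A_j\subset E^\times$ be a complement to the torsion in the group generated by
the conjugates of $\alpha_j$. Put $\A=\bigoplus_j\A_j$. Let $\Gamma$ have the basis
$\gamma_0,\dots,\gamma_n$, with dual basis $\gamma_j^*$. Let $\phi(\chi,\gamma_0)=1$, and for $j\ge1$ let
$\phi(\chi,\gamma_j)$ be the $j$th component of $\chi$. Then
\[
V=\Q\gamma_0^*\oplus U,\qquad U=\bigoplus_{j\ge1}U_j,\qquad U_j=(\A_j)_\Q\oplus\Q\gamma_j^*,\qquad
\dim U_j=1+\rho(\alpha_j).
\]
Every sum of some of the spaces $\Q\gamma_0^*,U_1,\dots,U_n$ is algebraic.

For $v\mid\infty$, let $\chi_v\in\A$ be the element whose $j$th component is $\sigma_v^{-1}(\alpha_j)$ up
to a root of unity. Put
\[
\zeta_v=\chi_v\oplus\ell_0,\qquad\ell_0=2\pi\ii\,\gamma_0^*+\sum_j\lambda_j\gamma_j^* .
\]
The form $\zeta_v$ is logarithmic at $v$, and $\ell_0$ does not depend on $v$.

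\emph{The weights.} As a basis of $U_j$ take a basis of $\A_j$ together with $\gamma_j^*$. At $v\in\cS$
give all these vectors the weight $y_{v,j}$. At a finite place complete the basis by $\gamma_0^*$, with
weight $0$. At an infinite place complete it by $\zeta_v$, with weight $y_0$. Ordered by decreasing
weights, these bases are a weight system, and
\[
\deg V=y_0-\sum_j(1+\rho(\alpha_j))n_j=\eps>0 .
\]

\begin{lemma}\label{lem:deg}
If $W$ is algebraic and $\deg W>0$, then $\ell_0\in W^\Gamma_\C$.
\end{lemma}
\begin{proof}
Put $W_0=W\cap U=W^\A\oplus W_0^\Gamma$. Choose sets $I^\A$ and $I^\Gamma$ of coordinates on $U$ that
restrict to bases of the duals of $W^\A$ and $W_0^\Gamma$, and put $I=I^\A\cup I^\Gamma$. By
\eqref{signs}, the weights of the indices in $I$, summed over $\cS$ with the factors $d_v$, give at most
$0$. So \eqref{degI} excludes $W=W_0$. Hence $W=W_0\oplus\Q\ell_1$, where $\ell_1\in W^\Gamma$ and
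$\ell_1(\gamma_0)=1$.

Suppose $\ell_0\notin W_\C^\Gamma$. Then $\ell_2=\ell_1-\ell_0/(2\pi\ii)$ lies in $U_\C$ but not in
$(W_0^\Gamma)_\C$. So there is $j\ge1$ such that $I^\Gamma$ and the coordinate of $\gamma_j^*$ are together
independent on $(W_0^\Gamma)_\C+\C\ell_2$.

At a finite place, let $I_v$ consist of $I$ and the index of $\gamma_0^*$. These coordinates are
independent on $W$. At an infinite place, let $I_v$ consist of $I$ and the index of $\gamma_j^*$. The
projection of $\ell_1$ to $U_\C$ along $\zeta_v$ has the $\Gamma^*$-component $\ell_2$, so these
coordinates are independent on $W_\C$ as well. Now \eqref{degI} and \eqref{signs} give
$\deg W\le\sum_{v\mid\infty}d_vy_{v,j}\le0$, a contradiction.
\end{proof}

Take $W$ and $\sigma$ as in Lemma~\ref{lem:slope}. Here $\sigma>0$, because $\deg V>0$. Put
\[
x=b_0\gamma_0+\sum_j\beta_j\gamma_j .
\]
Let $a\oplus\ell\in\Pi(B,\sigma/2)$. We estimate $\ell(x)\in E$ at every place.
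\begin{itemize}[leftmargin=2em]
\item Outside $\cS$, $|\ell(x)|_v\le1$.
\item At a finite place of $\cS$, $|\ell(x)|_v\le\max\big(1,\max_jB^{y_{v,j}}|\beta_j|_v\big)\le B^{o(1)}$.
\item At an infinite place, \eqref{conj} gives
\[
|\ell(x)|_v\le B^{-\sigma/2}\Big(B^{y_0}|\Lambda|+\sum_jB^{y_{v,j}}|\beta_j|_v\Big)\le B^{-\sigma/2+o(1)} .
\]
\end{itemize}
By the product formula, $\ell(x)=0$ for large $B$. By Lemma~\ref{lem:slope}, all of $W^\Gamma$ then
vanishes at $x$. By Lemma~\ref{lem:deg}, $\Lambda=\ell_0(x)=0$. This contradicts the choice of the
sequence. \qed

\subsection{Proofs of the corollaries}
\emph{Corollary~\ref{cor:pow}.} Suppose $0<|\prod\alpha_j^{b_j}-1|<\frac12$. The principal logarithm of
the product is then a nonzero number $\Lambda$ as in the theorem, and
$|\Lambda|\le2|\prod\alpha_j^{b_j}-1|$. Part (a) is the case $s=1$.

For (b), write $u_j(k)=\sum_lp_{jl}(k)\vartheta_l^k$ for large $k$, with nonzero algebraic integers
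$\vartheta_l$ and nonzero polynomials $p_{jl}$. Let $S$ contain the primes dividing the norms of the
$\vartheta_l$, and let $e$ be a common denominator of the $p_{jl}$. Apply the theorem to $e\Lambda$, with
$\beta_{jl}=e\,p_{jl}(k)\vartheta_l^k$. Here $[\beta_{jl}]=k^{O(1)}$ and $B=e^{O(k)}$.

\emph{Corollary~\ref{cor:dig}.} Two of the blocks of length $k$ that follow the positions
$0,1,\dots,p(k)$ coincide. So there are $0\le u<u'\le p(k)$ and $q\in\Z$ with
$|(b^{u'}-b^u)\xi-q|\le b^{-k}$. Apply the theorem with $b_1=b^{u'}-b^u$ and
$(\lambda_1,b_0)=(2\pi\ii\xi,-q)$ or $(2\pi\xi,\ii q)$. It gives $b^{-k}\gg b^{-\eps p(k)}$. Hence
$\liminf p(k)/k\ge1/\eps$ for every $\eps>0$. This passage from repetitions to approximations is that of
Adamczewski and Bugeaud \cite{AB}.

\emph{Corollary~\ref{cor:dyn}.} For (a), write $x=\sin^2\varphi$ and $\alpha=e^{4\ii\varphi}$. Then $\alpha$
is algebraic, $f^{\circ k}(x)=\sin^2(2^k\varphi)$, and
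\[
|(f^{\circ k})'(x)|=2^k\,|\alpha^{2^k}-1|/|\alpha-1|\ne0 .
\]
For (b), the resultant has modulus $|a|^q\prod|\alpha^q-1|$, where $a$ is the leading coefficient of $F$
and $\alpha$ runs over its roots. In both cases apply Corollary~\ref{cor:pow}(a) to the numbers $\alpha$ of
modulus one. \qed

\section{The zero estimate}\label{sec:int}

\subsection{Generic forms}
Identify $\A=\Z^g$ and $\Gamma=\Z^r$. Let $\phi_j(\gamma)$ be the value of $\phi$ at the $j$th basis vector
of $\A$ and at $\gamma$. Let $K\ge2$ be an integer.

\begin{definition}\label{def:gen}
A form $a\oplus\ell\in V_E$ is \emph{$K$-generic} if the following hold.
\begin{enumerate}[label=(G\arabic*),leftmargin=3em]
\item $a\cdot z\ne0$ for every nonzero $z\in\Z^g$ of Euclidean length at most $g^2K^{r+1}$.
\item $\ell(\gamma)\ne0$ for every nonzero $\gamma\in\Z^r$ whose coordinates are less than $K$ in modulus
and which has $\phi_j(\gamma)=1$ for all $j$.
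\end{enumerate}
\end{definition}

The forms that are not $K$-generic lie in finitely many proper algebraic subspaces, namely the spaces
$z^\perp\oplus\Gamma^*_\Q$ and $\A_\Q\oplus\gamma^\perp$. The zero form is not generic.

\subsection{Numerical data}
Let $m\ge2$ be an integer, $D=g+m$ and $\Theta=2mD^3$. We require a rational number $\theta$ and integers
$w_1,\dots,w_m$ such that, with $w_0=m$,
\begin{gather}
K>\Theta,\qquad\tfrac12\le\theta<1,\qquad\frac m{m+1}<K^N\theta^m<e^{-1/(2m)},\label{data}\\
w_i>(2\Theta w_{i-1})^D\qquad(1\le i\le m).\label{sep}
\end{gather}

\subsection{Centers and charts}
Let $L_i=(a_{i1},\dots,a_{ig})\oplus\ell_i$, for $1\le i\le m$, be $K$-generic forms. Embed $E$ in $\C$ and
put $\cP=\C[Y_1,\dots,Y_g,X_1,\dots,X_m]$. For each $\gamma\in\{0,\dots,K-1\}^r$, the formulas
\begin{equation}\label{chart}
Y_j=\phi_j(\gamma)(1+t_j),\qquad X_i=\ell_i(\gamma)+u_i+\sum_ja_{ij}\log(1+t_j)
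\end{equation}
define formal coordinates $(t,u)$ at a point of $\C^D$, the \emph{center} $\gamma$. By (G2) the $K^r$
centers are distinct.

Give each of the $D$ coordinates $x$ two weights:
\[
(\omega_x,\tau_x)=(mK,\,m)\ \text{ for }Y_j\text{ and }t_j,\qquad
(\omega_x,\tau_x)=(w_i,\,w_i/\theta)\ \text{ for }X_i\text{ and }u_i .
\]
The \emph{degree} of a polynomial is the largest $\omega$-weight of its monomials $Y^hX^k$. Its
\emph{order} at a center is the least $\tau$-weight of a monomial $t^\mu u^\kappa$ in its expansion there.
Note that
\begin{equation}\label{vol}
K^r\prod_x\frac{\omega_x}{\tau_x}=K^N\theta^m .
\end{equation}

\begin{proposition}\label{prop:zero}
Assume \eqref{data} and \eqref{sep}. For all sufficiently divisible positive integers $H$, no nonzero
polynomial of degree at most $H$ has order at least $H'=(1+1/m)H$ at every center.
\end{proposition}

\section{The curve inequality}\label{sec:curve}

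\subsection{Degree and contact}
Let $\mathcal C\subset\C^D$ be an irreducible curve, and let $p$ run over the points of its smooth
complete model. Put
\[
\deg_\omega\mathcal C=\sum_p\max\Big(0,\ \max_x\frac{-\ord_px}{\omega_x}\Big).
\]
Thus the function $x$ has at most $\omega_x\deg_\omega\mathcal C$ poles on the curve. If $p$ lies over a
center, put
\[
h_p=\min\Big(\min_j\frac{\ord_pt_j}{m},\ \min_i\frac{\ord_pu_i}{w_i/\theta}\Big).
\]
Otherwise put $h_p=0$.

\begin{proposition}\label{prop:curve}
Every such curve satisfies $\sum_ph_p\le\deg_\omega\mathcal C$.
\end{proposition}

\subsection{A multiplicity lemma}
The \emph{frame} consists of the derivations
\[
\cD_{Y_j}=Y_j\partial_{Y_j}+\sum_ia_{ij}\partial_{X_i},\qquad\cD_{X_i}=\partial_{X_i}.
\]
They commute and do not raise the degree. In each chart they are $(1+t_j)\partial_{t_j}$ and
$\partial_{u_i}$. So a word $\cD^\nu=\prod\cD_x^{\nu_x}$ lowers the order by at most its \emph{cost}
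$\sum\nu_x\tau_x$.

Let $\fq\subset\cP$ be a prime of height $d\ge1$ that contains no $Y_j$, with residue field $k(\fq)$. Its
\emph{normal space} is the dual of $\fq\cP_\fq/\fq^2\cP_\fq$. Every derivation defines a normal vector. A
set $J$ of $d$ indices is a \emph{coordinate basis} if the $\partial_x$, $x\in J$, give a basis of the
normal space. It is a \emph{frame basis} if the $\cD_x$, $x\in J$, do.

\begin{lemma}\label{lem:mult}
Let $\fq$ be minimal over an ideal $I$ generated by polynomials of degree at most $n$. Suppose that all
words of cost at most $n/(2mD^2)$ map $I$ into $\fq$. Then, for every coordinate basis $J$ and every frame
basis $J'$,
\[
\prod_{x\in J}\omega_x\le\Theta^d\prod_{x\in J'}\tau_x .
\]
\end{lemma}
\begin{proof}
Let $e$ be the length of $\cP_\fq/I\cP_\fq$. Let $\mathcal R$ be the quotient of $k(\fq)[[s_x:x\in J']]$ by
the monomials of $\tau$-weight greater than $n/(2mD^2)$. The Taylor map
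\[
F\mapsto\sum_{\nu\in\N^{J'}}(\cD^\nu F\bmod\fq)\,s^\nu/\nu!
\]
is a local homomorphism $\cP_\fq\to\mathcal R$ that kills $I$. It is surjective on residue fields and,
since $J'$ is a frame basis, on cotangent spaces. So it is surjective. The monomials with
$\nu_x\tau_x\le n/\Theta$ for all $x$ survive in $\mathcal R$. Hence
\[
e\ge\prod_{x\in J'}\frac n{\Theta\tau_x}.
\]

The coordinates outside $J$ form a transcendence basis of $k(\fq)$. Pass to an algebraic closure of the
field they generate. Then $I$ has an isolated zero $(x^0)_{x\in J}$ of length $e$ in the space of the $d$
remaining coordinates. The substitution $x=x^0+z_x^{\omega_x}$ is finite and flat, and it multiplies this
length by $\prod_J\omega_x$. It turns the generators of $I$ into polynomials of ordinary degree at most $n$.
B\'ezout's inequality, applied to $d$ general linear combinations of them, gives
$e\prod_J\omega_x\le n^d$. The two bounds for $e$ prove the lemma.
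\end{proof}

\subsection{Proof of Proposition \ref{prop:curve}}
Suppose $\sum h_p>\deg_\omega\mathcal C$. Then $\mathcal C$ passes through a center, so its prime ideal
$\mathfrak p$ contains no $Y_j$.

\emph{Step 1: an auxiliary polynomial.} Put $\eta=1/(2mD)$. By \eqref{data},
$(1+\eta)^DK^N\theta^m<1$. Counting monomials and using \eqref{vol}, we find for large $n$ a polynomial
$F\ne0$ of degree at most $n$ and of order at least $(1+\eta)n$ at all centers.

Apply to $F$ a word of cost at most $\eta n$. On the curve the result has at least $n\sum h_p$ zeros and
at most $n\deg_\omega\mathcal C$ poles. So it lies in $\mathfrak p$.

\emph{Step 2: a persistent component.} For $0\le s\le D$, let $I_s\subset\mathfrak p$ be generated by the
images of $F$ under the words of cost at most $s\eta n/D$. The heights of the ideals $I_s\cP_{\mathfrak p}$
are nondecreasing and lie between $1$ and $D-1$. So two consecutive heights are equal, and some prime
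$\fq\subset\mathfrak p$ is minimal over both $I_s$ and $I_{s+1}$. By Leibniz's rule, Lemma~\ref{lem:mult}
applies to $I_s$ and $\fq$.

\emph{Step 3: a differential relation.} Suppose all $\partial_{X_i}$ were zero in the normal space. Then
some set of torus indices would be both a coordinate basis and a frame basis. The lemma would give
$K\le\Theta$, contrary to \eqref{data}.

So let $i$ be the largest index for which $\partial_{X_i}$ is not zero in the normal space. Some
coordinate basis contains $X_i$, and no basis contains an $X_l$ with $l>i$. If a frame basis omitted $X_i$,
the lemma would give $w_i\le(2\Theta w_{i-1})^d$, contrary to \eqref{sep}. Thus the frame vectors other
than $\partial_{X_i}$ do not span the normal space, and a nonzero conormal vector annihilates them all.
That vector is a multiple of $dX_i-\sum_ja_{ij}\,dY_j/Y_j$.

This form therefore vanishes on the smooth locus of the variety of $\fq$. It then vanishes on
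$\mathcal C$, as one sees on a subvariety dominating $\mathcal C$ in a resolution of that variety. So
\begin{equation}\label{diff}
dX_i=\sum_ja_{ij}\frac{dY_j}{Y_j}\qquad\text{on }\mathcal C .
\end{equation}

\emph{Step 4: all $Y_j$ are constant on $\mathcal C$.} In this case $X_i$ is constant by \eqref{diff}. By
(G2) the curve contains only one center $\gamma$. On it $t=0$ and $u_l=X_l-\ell_l(\gamma)$. Choose $l$ with
$X_l$ nonconstant. Comparing the zeros and poles of $u_l$ gives
$(w_l/\theta)\sum h_p\le w_l\deg_\omega\mathcal C$, a contradiction.

\emph{Step 5: some $Y_j$ is not constant.} Put $z_p=(\ord_pY_j)_j\in\Z^g$. Let $\mathcal N\ne0$ be the
lattice of integer points in the span of the $z_p$. Taking residues in \eqref{diff} shows that
$(a_{ij})_j$ annihilates $\mathcal N$. By (G1), all nonzero vectors of $\mathcal N$ are longer than
$T=g^2K^{r+1}$.

By Minkowski's first theorem, the first minima of $\mathcal N$ and of its dual have product at most $g$.
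So there is a nonzero homomorphism $\psi:\mathcal N\to\Z$ with $|\psi(z)|\le(g/T)|z|$. Extend $\psi$ to
$\Z^g$. The monomial $Y^\psi$ has order $\psi(z_p)$ at $p$, so it is not constant on the curve. Its number
of poles is
\[
\frac12\sum_p|\psi(z_p)|\le\frac gT\sum_j\frac12\sum_p|\ord_pY_j|\le\frac{g^2mK}{T}\deg_\omega\mathcal C
=\frac m{K^r}\deg_\omega\mathcal C .
\]
At a given center, $Y^\psi$ minus its value there is a series in $t$ without constant term. It vanishes to
order at least $mh_p$ at each $p$ over that center. So each center contributes at most
$K^{-r}\deg_\omega\mathcal C$ to $\sum h_p$. There are $K^r$ centers, and we again have a contradiction. \qed

\section{From the curve inequality to injectivity}\label{sec:inj}

Choose an integer $R>0$ such that all $R/\omega_x$ and $R/\tau_x$ are integers. Let
$(\mathcal X,\mathcal L)$ be the polarized toric variety of the lattice simplex
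$\{\nu\ge0:\ \sum\omega_x\nu_x\le R\}$. It contains $\C^D$. The sections of $n\mathcal L$ are the polynomials
of degree at most $nR$, and $(\mathcal L^D)=R^D/\prod\omega_x$. The sections $1$ and $x^{R/\omega_x}$
generate $\mathcal L$. Hence $\mathcal L$ has degree $R\deg_\omega\mathcal C$ on the closure of a curve
$\mathcal C\subset\C^D$.

Let $\mathcal I$ be the ideal sheaf, cosupported at the centers, whose completion at each center is
generated by the $t_j^{R/m}$ and the $u_i^{R\theta/w_i}$. It is a complete intersection, of total
multiplicity $e=K^rR^D/\prod\tau_x$. Let $\mathcal E$ be the exceptional divisor on the normalized blow-up
of $\mathcal I$. Then $((-\mathcal E)^D)=-e$, and all mixed products of $\mathcal L$ and $\mathcal E$ vanish.

The class $\mathcal L-\mathcal E$ is nef. On a contracted curve, $-\mathcal E$ has positive degree. A curve
at infinity does not meet $\mathcal E$. On the strict transform of a curve $\mathcal C\subset\C^D$ the class
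has degree $R(\deg_\omega\mathcal C-\sum h_p)$, which is nonnegative by Proposition~\ref{prop:curve}.

Let $H=nR$ with $m\mid n$, and put $n'=(1+1/m)n$. Suppose $P\ne0$ has degree at most $H$ and order at least
$n'R$ at all centers. Every monomial of $\tau$-weight at least $n'R$ is integral over $\mathcal I^{n'}$. So
$P$ defines an effective divisor of class $n\mathcal L-n'\mathcal E$. By Kleiman's theorem
\cite[Theorem~1.4.9]{Lz}, a nef class has nonnegative top self-intersection on every subvariety. Therefore
\[
0\le(n\mathcal L-n'\mathcal E)\cdot(\mathcal L-\mathcal E)^{D-1}=n(\mathcal L^D)-n'e .
\]
By \eqref{vol} this says $K^N\theta^m\le m/(m+1)$, contrary to \eqref{data}. This proves
Proposition~\ref{prop:zero}. \qed

\section{The determinant and its arithmetic lower bound}\label{sec:ar}

\subsection{The setting of Sections \ref{sec:ar}--\ref{sec:par}}
A pairing and a weight system are fixed. Enlarge $\cS$ so that $\phi$ takes its values in the $\cS$-units.
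At the new places use the standard basis with zero weights. This changes neither $\Pi(Q)$ nor $\deg V$.

Let $0<\delta<1/(2N)$, and for an integer $m$ put
\[
K=\lceil e^{\delta m}\rceil .
\]
Choose a rational $\theta>0$ that satisfies the last condition of \eqref{data}. This is possible because
$\log(1+1/m)>1/(2m)$. As $m\to\infty$ we have $\theta\to e^{-N\delta}\in(\frac12,1)$, and $K$ outgrows
$\Theta$. So all of \eqref{data} holds for large $m$.

Suppose given $K$-generic forms $L_i\in\Pi(Q_i)$, for $1\le i\le m$, such that the integers
$w_i=\lceil\log Q_i\rceil$ satisfy \eqref{sep}. Finally, $H$ is a large integer as in
Proposition~\ref{prop:zero}.

\subsection{The matrix}
The \emph{columns} are the $M$ monomials $Y^hX^k$ of degree at most $H$. The \emph{rows} are the triples
$(\gamma,\mu,\kappa)$, where $\gamma$ is a center and $t^\mu u^\kappa$ has $\tau$-weight less than $H'$. An
entry is the coefficient of $t^\mu u^\kappa$ in $Y^hX^k$ in the chart \eqref{chart}. Writing $|\cdot|$ for
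the $\ell^1$-norm of a multi-index, we have
\begin{equation}\label{ranges}
|h|\le\frac H{mK},\qquad w\cdot k\le H,\qquad|\mu|\le\frac{2H}m,\qquad w\cdot\kappa\le\theta H',
\end{equation}
and, as $H\to\infty$,
\begin{equation}\label{count}
M\sim\frac{H^m(H/mK)^g}{(m+g)!\,\prod_iw_i}.
\end{equation}

By Proposition~\ref{prop:zero} the matrix has rank $M$. List the rows by nondecreasing $|\mu|$, and select
each row that is independent of the earlier ones. Let $\Delta\in E^\times$ be the determinant of the $M$
selected rows.

\subsection{The lower bound}
\begin{proposition}\label{prop:lower}
We have $\sum_{v\in\cS}d_v\log|\Delta|_v\ge-4MH/m$.
\end{proposition}
\begin{proof}
Put $T_i=\lceil w_i/(\theta m)\rceil$. In the formula for $X_i$ in \eqref{chart}, replace each logarithm by
its Taylor polynomial of degree less than $T_i$. This amounts to adding to $u_i$ a series in $t$ without
constant term and of $\tau$-weight at least $w_i/\theta$. So every row changes by a combination of rows
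with smaller $|\mu|$. Those rows are in turn combinations of earlier selected rows. Hence $\Delta$ does not
change.

After the replacement, the column $Y^hX^k$ becomes $\cS$-integral on multiplication by
$\prod_i\operatorname{lcm}(1,\dots,T_i-1)^{k_i}$. By Chebyshev's bound, the logarithm of this integer is at
most $2\sum k_i(T_i-1)\le4H/m$. So $\sum_{v\notin\cS}d_v\log|\Delta|_v\le4MH/m$, and the product formula
finishes the proof.
\end{proof}

\section{The local upper bounds}\label{sec:an}

Put
\[
A_f=e^{-f\delta-\delta^2},\qquad\Omega_v=\sum_{f=1}^{N-1}(c_{v,f}-c_{v,f+1})A_f .
\]
Let $\bar k$ be the mean of $w\cdot k/H$ over the columns. Let $\bar\kappa$ be the mean of $w\cdot\kappa/H$
over the selected rows. Neither depends on $v$.

\begin{proposition}\label{prop:upper}
Let $m$ be large in terms of $\delta$, the pairing and the weight system. Then, for all large $H$ and all
$v\in\cS$,
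\[
\frac{\log|\Delta|_v}{MH}\le c_{v,1}\bar k-c_{v,N}\bar\kappa-\Omega_v+\frac Cm .
\]
\end{proposition}

We fix $v\in\cS$ and omit it from the notation.

\subsection{Expansion of the entries}
A \emph{function} is a family, indexed by the centers, of power series in $t$ over $E_v$. Its norm
$\|\cdot\|$ is the supremum over all centers and over a polydisc. The radius of the polydisc is $\frac12$
if $v\mid\infty$. If $v\mid p$ the radius is $1/p$, and we use the Gauss norm. A form $a\oplus\ell$ and a
vector $h\in\Z^g$ define the functions
\[
\ell(\gamma)+\sum_ja_j\log(1+t_j),\qquad Y^h=\phi(h,\gamma)(1+t)^h .
\]
The basis forms $e_l$, the monomials, and the coefficients that occur in the rows satisfy
\begin{equation}\label{norms}
\|e_l\|\le CK,\qquad\|Y^h\|\le e^{CK|h|},\qquad\big|[t^\mu]F\big|\le e^{CH/m}\|F\| .
\end{equation}

Write $L_i=\sum_lL_i^{(l)}$, where $L_i^{(l)}=\xi_{il}e_l$ and $|\xi_{il}|\le Ce^{c_lw_i}$. For $n\in\N^m$
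put $(L^{(l)})^n=\prod_i(L_i^{(l)})^{n_i}$. The entry in the row $(\gamma,\mu,\kappa)$ and the column
$Y^hX^k$ is the value at the center $\gamma$ of
\begin{equation}\label{entry}
\sum_{\substack{\mathbf n_1,\dots,\mathbf n_N\in\N^m\\ \mathbf n_1+\dots+\mathbf n_N=k-\kappa}}
\frac{k!}{\kappa!\,\mathbf n_1!\cdots\mathbf n_N!}\ [t^\mu]\ Y^h\prod_l(L^{(l)})^{\mathbf n_l}.
\end{equation}
For a term of this sum put $\nu_f=\kappa+\sum_{l>f}\mathbf n_l$. Summation by parts gives
\begin{equation}\label{abel}
\sum_lc_l\,w\cdot\mathbf n_l=c_1\,w\cdot k-c_N\,w\cdot\kappa-\sum_{f<N}(c_f-c_{f+1})\,w\cdot\nu_f .
\end{equation}

The \emph{reduced size} of a quantity in this row and column is its absolute value divided by
$\exp(c_1w\cdot k-c_Nw\cdot\kappa)$. The multinomial coefficients in \eqref{entry} have sum at most
$(N+1)^{|k|}$. Since $|k|\le H/w_1$ and $w_1\ge m^2\ge m\log K$, we have
$(CK(N+1))^{|k|}\le e^{CH/m}$. With \eqref{ranges}, \eqref{norms} and \eqref{abel} we obtain the following.
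\begin{itemize}[leftmargin=2.5em]
\item[$(*)$] Any set of terms of \eqref{entry} on which $\sum_f(c_f-c_{f+1})\,w\cdot\nu_f\ge Z$ has a sum of
reduced size at most $e^{CH/m-Z}$. One may always take $Z=0$.
\end{itemize}

\subsection{Functions generated by a special subspace}
\begin{lemma}\label{lem:rank}
Let $f$ be a jump, and let $F$ be the span of $e_1,\dots,e_f$. Let $m$ be large and $H\ge mK$. There are a
space $\mathcal F$ of functions with
\[
\dim\mathcal F\le C\,m^gK^f(H/mK)^g
\]
and functions $\widetilde Y^h$, for $|h|\le H/(mK)$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item $\widetilde Y^hP\in\mathcal F$ for every polynomial $P$ of ordinary degree at most $H$ in the elements
of $F$.
\item If $v$ is finite, $\widetilde Y^h-Y^h$ has no terms of degree at most $H$ in $t$. If $v$ is infinite,
$\|\widetilde Y^h-Y^h\|\le(C/m)^H$.
\end{enumerate}
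\end{lemma}
\begin{proof}
Since $F$ is special, it has a fixed basis $z_1,\dots,z_{g'},\psi_1,\dots,\psi_{r'}$, with $g'+r'=f$, of the
following kind. The $\psi_l$ lie in $\Gamma^*$, and $z_l=\chi_l\oplus\ell'_l$ with independent $\chi_l\in\A$.
\begin{itemize}[leftmargin=2em]
\item If $v$ is infinite, we take the $z_l$ logarithmic and replace them by suitable multiples. Then
$Y^{\chi_l}=\exp z_l$ as functions.
\item If $v$ is finite, we take $\ell'_l=0$ and replace the $\chi_l$ by suitable multiples. Then
$\phi(\chi_l,\gamma)$ depends only on $\psi(\gamma)=(\psi_1(\gamma),\dots,\psi_{r'}(\gamma))$. Moreover
$Y^{\chi_l}=\phi(\chi_l,\gamma)\exp z_l$ as formal series, and $z_l$ has no constant term.
\end{itemize}
In both cases $\psi$ takes at most $CK^{r'}$ values on the centers.

Complete the $\chi_l$ to a basis of a sublattice of finite index in $\Z^g$. Each $h$ in question can then be
written $h=h''+\sum_{l\le g'}h'_l\chi_l$ with integers $h'_l$. Here $|h'|$ and $|h''|$ are at most $CH/(mK)$,
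and $h''$ takes at most $C(H/mK)^{g-g'}$ values. So $Y^h$ is the product of $Y^{h''}$, of
$\exp(\sum h'_lz_l)$, and of a factor depending only on $\psi(\gamma)$. The last factor is $1$ when $v$ is
infinite. Define $\widetilde Y^h$ by replacing the exponential by its Taylor polynomial of degree $H$.

Property (b) is clear at a finite place. At an infinite place $\|\sum h'_lz_l\|\le CH/m$, so the remainder
of the exponential is at most $2(eC/m)^H$. Also $\|Y^{h''}\|\le e^{CH/m}$, and (b) follows.

Let $\mathcal F$ be spanned by the products of a $Y^{h''}$, a monomial of degree at most $2H$ in the $z_l$,
and the indicator of a value of $\psi$. Then (a) holds, and
\[
\dim\mathcal F\le C(H/mK)^{g-g'}H^{g'}K^{r'}=Cm^{g'}K^f(H/mK)^g .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}
Say that a term of \eqref{entry} has \emph{type} $f$ if $f$ is the largest jump with $w\cdot\nu_f\le A_fH$.
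A term may have no type. In each term of type $f$, replace $Y^h$ by the function $\widetilde Y^h$ of
Lemma~\ref{lem:rank} for that $f$. Let $\mathcal M'$ be the matrix formed by the sums of these modified
terms. Write the matrix of the selected rows as $\mathcal M'+\mathcal M''$.

\emph{The entries of $\mathcal M''$ are small.} By $(*)$, the terms without a type contribute a reduced size
at most $e^{CH/m-H\Omega}$. At a finite place the modification changes nothing, since $|\mu|\le H$. At an
infinite place it contributes at most $e^{CH/m}(C/m)^H$. As $\Omega\le c_1-c_N$, this is at most
$e^{CH/m-H\Omega}$ for large $m$. So the entries of $\mathcal M''$ have reduced size at most
$e^{CH/m-H\Omega}$. By $(*)$ with $Z=0$, those of $\mathcal M'$ have reduced size at most $e^{CH/m}$.

\emph{The rank of $\mathcal M'$ is small.} Fix a jump $f$ and a vector $\nu\in\N^m$ with
$w\cdot\nu\le A_fH$. Whether a term has type $f$ depends only on
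$\kappa,\mathbf n_{f+1},\dots,\mathbf n_N$. So the sum over $\mathbf n_1,\dots,\mathbf n_f$ is unrestricted,
and the terms of type $f$ with $\nu_f=\nu$ add up to
\[
[t^\mu]\ \Psi\cdot\binom k\nu\,\widetilde Y^h\,\big(L^{(1)}+\dots+L^{(f)}\big)^{k-\nu},
\]
taken at the center $\gamma$. The function $\Psi$ depends on $f$, $\nu$ and $\kappa$, but not on the column.
The remaining factor does not depend on the row, and it lies in $\mathcal F$. So these terms form a matrix
of rank at most $\dim\mathcal F$.

The number of possible $\nu$ is asymptotic to $(A_fH)^m/(m!\prod w_i)$. By \eqref{count}, for large $H$,
\[
\frac{\operatorname{rank}\mathcal M'}M\le C\sum_fm^{2g}K^fA_f^m\le Cm^{2g}e^{-\delta^2m}\le\frac1m ,
\]
provided that $m$ is large.

\emph{The determinant.} Expand $\det(\mathcal M'+\mathcal M'')$ multilinearly in the rows. A summand with
more than $M/m$ rows from $\mathcal M'$ vanishes. Therefore
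\[
|\Delta|\le2^MM!\,\exp\Big(MH\big(c_1\bar k-c_N\bar\kappa-(1-1/m)\Omega+C/m\big)\Big).
\]
Since $M$ grows polynomially in $H$, we have $\log(2^MM!)=o(MH)$. The proposition follows. \qed

\section{Parameters and the end of the proof}\label{sec:par}

We prove Theorem~\ref{thm:sub}. Put
\[
c^+=\sum_{v\in\cS}d_vc_{v,1},\qquad c^-=\sum_{v\in\cS}d_vc_{v,N}.
\]
Then $c^-\le(\deg V)/N<0$. If $c^+<0$, the product formula applied to each standard coordinate shows that
$\Pi(Q)=\{0\}$ for large $Q$. So we may assume $c^+\ge0$.

In the setting of Section~\ref{sec:ar} we have $\bar k\le1$ and $\bar\kappa\le\theta(1+1/m)$.
Propositions~\ref{prop:lower} and~\ref{prop:upper} therefore give
\begin{equation}\label{final}
0\le c^+-c^-\theta\Big(1+\frac1m\Big)-\sum_vd_v\Omega_v+\frac Cm .
\end{equation}
The right side does not involve the forms $L_i$. As $m\to\infty$ it tends to
\[
\sum_vd_v\Big(\sum_{f<N}(c_{v,f}-c_{v,f+1})(1-A_f)+c_{v,N}(1-e^{-N\delta})\Big).
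\]
We have $1-A_f=f\delta+O(\delta^2)$ and $\sum_{f<N}f(c_{v,f}-c_{v,f+1})+Nc_{v,N}=\sum_lc_{v,l}$. So the limit
equals
\[
\delta\deg V+O(\delta^2).
\]

The parameters are now fixed one after another.
\begin{enumerate}[leftmargin=2em]
\item Take $\delta$ so small that this limit is negative.
\item Take $m$ so large that \eqref{data} holds, Proposition~\ref{prop:upper} applies, and \eqref{final} is
false. This fixes $K$ and $\theta$.
\item Suppose that $\Pi(Q)$ contains a $K$-generic form for arbitrarily large $Q$. Choose such forms
$L_1,\dots,L_m$ successively, with $Q_i$ large enough for \eqref{sep}.
\item Take $H$ large and sufficiently divisible. Then \eqref{final} holds, a contradiction.
\end{enumerate}
So for large $Q$ no element of $\Pi(Q)$ is $K$-generic. Thus $\Pi(Q)$ lies in the finitely many proper
algebraic subspaces listed after Definition~\ref{def:gen}. This proves Theorem~\ref{thm:sub}, and with it
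Theorem~\ref{main}. \qed

\section{Remarks}\label{sec:rem}

\subsection{What is taken from earlier work}
The weighted simplices, the charts \eqref{chart}, the truncation in Proposition~\ref{prop:lower} and
Steps~1--3 of Section~\ref{sec:curve} follow \cite{OAI} as developed in \cite{L,C}. So does the passage to a
nef class on a blow-up. Lemma~\ref{lem:mult} is the transverse multiplicity lemma used in \cite{L,C},
reproved here. It descends from Philippon's zero estimate \cite{Ph} and Faltings's product theorem
\cite{Fa}. Interpolation determinants are due to M.~Laurent. Lemma~\ref{lem:slope} adapts the slope
formalism of \cite{FW}.

\subsection{The theorem of \texorpdfstring{\cite{C}}{[C]}}
It is a special case of Theorem~\ref{thm:sub}. Let $a_1,\dots,a_n$ be multiplicatively independent positive
rational numbers. Take $E=\Q(\ii)$, $\A=\Z$, $\Gamma=\Z^n$ and $\phi(1,\gamma)=\prod a_j^{\gamma_j}$. Give the
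logarithmic form $1\oplus(\log a_j)_j$ the weight $1$, and give the standard basis of $\Gamma^*$ the weight
$-1/n-\eps$. Every proper algebraic subspace lies in $\Gamma^*_\Q$. So the inequality
$\max_j|q\log a_j-p_j|\le q^{-1/n-\eps}$ has only finitely many integer solutions with $q\ge1$. Khintchine's
transference principle turns this into \cite[Theorem~1.1]{C}.

\subsection{What is not proved}
For unrestricted coefficients, \eqref{eq:main} does not reach the Lang--Waldschmidt exponent. In
particular it does not improve the upper bound $3$ of \cite{L} for the irrationality exponent of
$\log3/\log2$. For real logarithms and $S$-unit coefficients one expects $B^{1-\eps}$ in place of
$B^{-\eps}$, so the exponent is optimal only when the free multiple of $2\pi\ii$ is in play.

Two features of the proof are responsible. First, the gain at a finite place needs all $m$ forms to
degenerate at that same place, so $S$ must be fixed. Second, the subspace $U$ of Section~\ref{sec:red} is
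algebraic only because $e^{2\pi\ii}=1$. We have not treated elliptic or abelian logarithms.

\subsection{Ineffectivity}
The argument excludes $m$ generic forms at widely separated scales. It does not bound the size of any one
of them. So the constants in Theorem~\ref{main} and Corollary~\ref{cor:pow} are not effective.

\end{document}
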